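\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Random Walk under Anchored Isoperimetric Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study simple random walk on a graph of bounded degree in which an
isoperimetric inequality is known only for the connected sets that
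contain a fixed root. We prove that such an anchored inequality of
dimension $d$ forces the return probability to be $O(n^{-d/2})$, for
every $d\geq1$. This answers a question of Pete. We also find the
optimal bound for logarithmic isoperimetric profiles, where anchoring
does change the rate of decay. Finally we show that the walk is
diffusive when the volume growth matches the anchored dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Isoperimetric inequalities are a basic tool for bounding the transition
probabilities of a random walk. If every finite set $S$ in a graph of
bounded degree has at least $c|S|^{1-1/d}$ boundary edges, then the
$n$-step transition probabilities are $O(n^{-d/2})$, see \cite{Va85}
and \cite{MP05}. This hypothesis is fragile. A supercritical
percolation cluster, for example, contains arbitrarily long dangling
paths. It is therefore natural to impose the inequality only on
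connected sets that contain a given root. Such \emph{anchored}
inequalities go back to Thomassen \cite{Th92} and to Benjamini, Lyons
and Schramm \cite{BLS99}. They survive many random perturbations, see
\cite{CP04} and \cite{Pe08}.

Several consequences of the usual inequalities are known to follow
from the anchored ones. For transience see \cite{Th92}, for bounds on
effective resistance see \cite{LMS08}, and for exit and occupation
times see \cite{DR09}. In the case of anchored expansion, Vir\'ag
\cite{Vi00} proved that the walk has positive speed and that its
transition probabilities are at most $\exp(-cn^{1/3})$. The
corresponding problem in finite dimension was posed by Pete
\cite[Section 1]{Pe08}: does the anchored inequality of dimension $d$,
with no other assumption, imply that the return probability is
$O(n^{-d/2})$? To our knowledge this has remained open. The bound is
known for percolation clusters in $\BZ^d$, see \cite{MR04},
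\cite{Ba04} and \cite{Pe08}, but these proofs use the isoperimetry of
all moderately large connected sets in a box, wherever they lie. The
anchored Nash inequalities of \cite{MO16} concern weights on $\BZ^d$
and rest on different hypotheses.

We answer Pete's question affirmatively. The strategy has a parallel in
Rosenthal's work \cite{Ro10} on random walks on discrete point
processes. The walk there jumps over vacant stretches of the lattice.
Its isoperimetric inequality does not see their lengths, so it has
$d$-dimensional decay however long they are. The lengths are dealt with
separately, and an entropy argument turns the decay into a bound on the
displacement. In our problem no vacant set is given, and we
remove the small sets of poor isoperimetry. The idea of removing such
``islands'' and watching the walk on the remaining ``ocean'' is due to
Vir\'ag \cite{Vi00}. Here the islands have to depend on the time scale.
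The new points are a Nash inequality on the ocean (Proposition
\ref{prop:nash}), and the fact that large islands are so sparse that the
walk on the ocean hardly meets them (Lemma \ref{lem:w} and
\eqref{eq:operator}).

\subsection{The Model}

Let $G=(V,E)$ be an infinite connected graph with degrees at most
$\Delta$, and fix a root $o\in V$. We write $|x|$ for the graph distance
from $o$ to $x$, and $B(r)=\{x:|x|\leq r\}$. For $S\subset V$ we denote by
$\partial S$ the set of edges with exactly one endpoint in $S$. Let
$\{X_n\}_{n\geq0}$ be the simple random walk started at $o$, and let
$p_n(x,y)$ be its transition probabilities.

\begin{defn}
A \emph{profile} is a continuous nondecreasing function
$\vp:[1,\infty)\to[1,\infty)$ such that
\[\psi(s)=s/\vp(s)\]
is nondecreasing. For $\kappa\geq1$, the \emph{profile of dimension}
$d\geq1$ is $\vp(s)=\kappa s^{1/d}$, and the \emph{logarithmic profile of
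order} $a\geq0$ is $\vp(s)=\kappa(4a+1+\log s)^a$.
\end{defn}

The numbers $d$ and $a$ need not be integers. Since $\psi(s)/s$ is
nonincreasing, $\psi$ is subadditive. We assume the following about $G$:

\begin{ass}\label{ass}
Every finite connected set $S$ with $o\in S$ satisfies
$|\partial S|\geq\psi(|S|)$.
\end{ass}

The definition in \cite{Pe08} asks for this only when $S$ is large. The
two versions agree after a change of $\kappa$, because $\partial S$ is
never empty.

The letters $c$ and $C$ denote positive constants that may change from
line to line. They depend only on $\Delta$, $\kappa$, and $d$ or $a$, as
does the meaning of ``$n$ is large''.

\subsection{Main Results}$~$

\medskip
(1) Finite dimension - Anchoring does not affect the decay of the
return probability.

\begin{thm}\label{thm:power}
Let Assumption \ref{ass} hold with the profile of dimension $d\geq1$.
Then
\[p_n(o,o)\leq Cn^{-d/2}\qquad\forall n\geq1.\]
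\end{thm}

The lattice $\BZ^d$ shows that the exponent cannot be improved.

\medskip
(2) Logarithmic profiles - Here the usual, unanchored, inequality gives
the bound $C\exp(-cn^{1/(2a+1)})$. The anchored one gives a different
exponent. For $n\geq2$ put
\begin{equation}\label{eq:L}
L(n)=\left(\frac{n}{(\log n)^{2a}}\right)^{1/(2a+3)}.
\end{equation}

\begin{thm}\label{thm:log}
Let Assumption \ref{ass} hold with the logarithmic profile of order
$a\geq0$. Then
\[p_n(o,o)\leq Ce^{-cL(n)}\qquad\forall n\geq2.\]
\end{thm}

The case $a=0$ is Vir\'ag's bound on the return probability.

\medskip
(3) Diffusivity - If the balls around the root are no larger than the
anchored inequality requires, we get estimates from both sides.

\begin{thm}\label{thm:diff}
Let Assumption \ref{ass} hold with the profile of dimension $d\geq1$,
and suppose that $|B(r)|\leq\kappa r^d$ for all $r\geq1$. Then for all
$n\geq1$
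\[c\sqrt n\leq\BE|X_n|\leq C\sqrt n,\qquad
cn^{-d/2}\leq p_{2n}(o,o)\leq Cn^{-d/2}.\]
\end{thm}

(4) Optimality - Theorem \ref{thm:power} does not extend to
$\max_yp_n(o,y)$, in contrast with the unanchored case. The rate in
Theorem \ref{thm:log} is the right one, including the logarithm.

\begin{prop}\label{prop:sharp}
In each of the following cases there are $\Delta$ and $\kappa$ such that,
for every large $n$, some graph satisfying Assumption \ref{ass} has the
stated property.
\begin{enumerate}
\item For the profile of integer dimension $d\geq3$,
\[\max_yp_n(o,y)\geq cn^{-\frac d2+\frac{d-2}{2d}}.\]
\item For the logarithmic profile of order $a\geq0$,
\[p_{2n}(o,o)\geq e^{-CL(n)}.\]
\end{enumerate}
\end{prop}

\textbf{Structure of the paper.} Sect.~\ref{sec:prel} contains three
standard estimates. Sect.~\ref{sec:low} proves Theorem \ref{thm:power}
for $d<4$, where known methods suffice. The new arguments are in
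Sect.~\ref{sec:islands}--\ref{sec:deep}, which treat the islands, the
walk that jumps over them, and the large islands. Theorems
\ref{thm:power} and \ref{thm:log} are deduced in Sect.~\ref{sec:high}.
Theorem \ref{thm:diff} is proved in Sect.~\ref{sec:diff} and Proposition
\ref{prop:sharp} in Sect.~\ref{sec:ex}. We close with some open problems
in Sect.~\ref{sec:open}.

\section{The Lazy Walk And Three Standard Estimates}\label{sec:prel}

Let $\mu(x)\in[1,\Delta]$ be the degree of $x$. All inner products and
norms are those of $\ell^2(\mu)$. Let $P$ be the transition operator of
the lazy walk, which stays put with probability $1/2$ and otherwise makes
a simple random walk step. It is self-adjoint, with spectrum in $[0,1]$.
Writing $\nabla_ef$ for the difference of $f$ along an arbitrarily
oriented edge $e$, we set
\[\CE(f)=\langle f,(1-P)f\rangle=\frac12\sum_{e\in E}(\nabla_ef)^2.\]
Let $h_k(x)=P^k(o,x)/\mu(x)$. Then $h_k=P^kh_0$ and
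$\langle h_k,h_l\rangle=h_{k+l}(o)$, and $h_k(o)$ is nonincreasing in $k$.

By the spectral theorem, $p_{2k}(o,o)$ is nonincreasing and
$p_{2k+1}(o,o)\leq p_{2k}(o,o)$. For $k\geq1$, the number of actual moves
among $2k$ lazy steps is even with probability $1/2$. Hence
\[p_{2k+1}(o,o)\leq p_{2k}(o,o)\leq2\Delta h_{2k}(o).\]
To prove Theorems \ref{thm:power} and \ref{thm:log} it is therefore
enough to bound $h_{4n}(o)$ for large $n$.

The first estimate is due to Carne \cite{Ca85}.

\begin{lem}\label{lem:carne}
For $k\geq1$ and $r\geq0$ there is a real polynomial $\Pi$ of degree at
most $r$ such that $\|Q^k-\Pi(Q)\|\leq2e^{-r^2/2k}$ for every
self-adjoint contraction $Q$.
\end{lem}

\begin{proof}
If $\xi$ is a sum of $k$ independent uniform signs, then
$\cos^k\theta=\BE\cos(\xi\theta)$. The function
$\BE[\cos(\xi\theta);|\xi|\leq r]$ is a polynomial of degree at most $r$
in $\cos\theta$. It differs from $\cos^k\theta$ by at most
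$\BP(|\xi|>r)\leq2e^{-r^2/2k}$. Now apply the spectral theorem.
\end{proof}

The second estimate concerns a single function with good level sets. Let
$g\geq0$ be such that $\{g>s\}$ is finite for all $s>0$. For $j\geq0$ let
$s_j$ be the $2^j$-th largest value of $g$, counted with multiplicity,
and put
\[g_j=\min\{(g-s_{j+1})_+,\ s_j-s_{j+1}\}.\]
Along each edge the numbers $\nabla_eg_j$ have the sign of $\nabla_eg$
and add up to it. In particular $\sum_j\CE(g_j)\leq\CE(g)$.

\begin{lem}\label{lem:levels}
Suppose that every nonempty set $S=\{g>s\}$, $s>0$, satisfies
$|\partial S|\geq\frac12\psi(|S|)$. Then
\[s_j-s_{j+1}\leq C\vp(2^j)\,2^{-j/2}\,\CE(g_j)^{1/2}.\]
\end{lem}

\begin{proof}
For $s_{j+1}\leq s<s_j$ we have $2^j\leq|\{g>s\}|<2^{j+1}$. Therefore
\[\sum_e|\nabla_eg_j|=\int_{s_{j+1}}^{s_j}|\partial\{g>s\}|\,ds
\geq\tfrac12(s_j-s_{j+1})\psi(2^j).\]
At most $\Delta2^{j+1}$ edges contribute to the sum, and the
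Cauchy--Schwarz inequality gives the claim.
\end{proof}

The third estimate is a form of Nash's iteration \cite{Na58}. Define
\[\Gamma(y)=\int_1^y\frac{\vp(s)^2}{s}\,ds,\qquad
\beta(t)=\frac1{\Gamma^{-1}(t)}.\]
Then $\beta(t)\leq Ct^{-d/2}$ for the profile of dimension $d$, and
$\beta(t)\leq C\exp(-ct^{1/(2a+1)})$ for the logarithmic profile of order
$a$.

\begin{lem}\label{lem:iter}
Let $b\geq1$ and $\ep\geq0$. Suppose that
$1\geq u_0\geq u_1\geq\dots\geq u_n\geq0$ and
\[u_j\leq\ep+C_0\big(b+\vp(m)^2\big)(u_j-u_{j+1})+\frac2m
\qquad\forall j<n,\ \forall m\geq1.\]
Then $u_n\leq2\ep+e^{-cn/b}+\beta(cn)$, where $c>0$ depends only on $C_0$.
\end{lem}

The proof is given in the Appendix.

\section{Dimension Smaller Than Four}\label{sec:low}

In this section we prove Theorem \ref{thm:power} for $1\leq d<4$. The
level sets of a Green function are connected and contain its pole, so
Assumption \ref{ass} applies to them. This observation is the basis of
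the estimates in \cite{LMS08} and \cite{DR09}.

\begin{proof}[Proof of Theorem \ref{thm:power} for $d<4$]
Let $g=\sum_{k\geq0}(1+1/n)^{-k-1}h_k$. Then
\begin{equation}\label{eq:resolvent}
\tfrac1ng+(1-P)g=h_0,\qquad\sum_x\mu(x)g(x)=n.
\end{equation}
For $s>0$ the set $\{g>s\}$ is finite. At a point where $g$ attains its
maximum over a component of this set, the left side of the first equation
is positive, so that point is $o$. Hence every nonempty level set is
connected and contains $o$, and Lemma \ref{lem:levels} applies.

By \eqref{eq:resolvent},
\[\CE(g_j)\leq\langle g_j,(1-P)g\rangle\leq g_j(o)\leq s_j-s_{j+1}.\]
Together with Lemma \ref{lem:levels} and the second equation in
\eqref{eq:resolvent}, this gives
\[s_j-s_{j+1}\leq C2^{j(2/d-1)},\qquad s_j\leq n2^{-j}.\]
Define $J$ by $2^J\leq n^{d/2}<2^{J+1}$. As $d<4$, we can fix $\theta$
with $\max\{0,1-2/d\}<\theta<1/2$. For $j<J$,
\[s_j\leq s_J+C\sum_{i=j}^{J-1}2^{i(2/d-1)}
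\leq C2^{J(2/d-1)}2^{\theta(J-j)}.\]
Consequently
\[\|g\|^2\leq\Delta\sum_{j\geq0}2^js_j^2
\leq C2^{J(4/d-1)}+Cn^22^{-J}\leq Cn^{2-d/2}.\]
On the other hand,
$\|g\|^2\geq e^{-2}\sum_{k,l<n}h_{k+l}(o)\geq e^{-2}n^2h_{2n}(o)$.
Thus $h_{2n}(o)\leq Cn^{-d/2}$.
\end{proof}

This argument uses only occupation times, and it cannot give a rate
better than $n^{-2}$. We return to this point in Sect.~\ref{sec:open}.

\section{Islands - Construction And Basic Properties}\label{sec:islands}

In Sect.~\ref{sec:islands}--\ref{sec:deep} the profile is either of
dimension $d\geq4$ or logarithmic. In both cases
\begin{equation}\label{eq:quarter}
s\mapsto\vp(s)s^{-1/4}\quad\text{is nonincreasing.}
\end{equation}
In particular $\psi$ increases strictly to infinity. Note also that
$\psi^{-1}(t)\geq t$.

Fix an integer $R\geq1$, write $B=B(R)$, and define
\begin{equation}\label{eq:scales}
v=\psi^{-1}\big(4\Delta(R+1)\big),\qquad
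v^*=2\psi^{-1}(4\Delta v),\qquad K=4\vp(v^*).
\end{equation}
Any connected set $X\subset B$ can be joined to $o$ by a path with at
most $R+1$ vertices. Assumption \ref{ass}, applied to the union, gives
$|\partial X|\geq\psi(|X|)-\Delta(R+1)$. Therefore
\begin{equation}\label{eq:large}
|\partial X|\geq\tfrac12\psi(|X|)\qquad
\text{if $X\subset B$ is connected and $|X|\geq v$.}
\end{equation}
The choice of $K$ ensures that
\begin{equation}\label{eq:K}
s/K\leq\tfrac14\psi(s)\qquad\text{for }1\leq s\leq v^*.
\end{equation}

\begin{defn}
Among the subsets of $B$ whose components all have at most $v^*$
vertices, including the empty set, let $I$ be one that maximizes
\[F(I)=|I|-K|\partial I|.\]
The components of $I$ are the \emph{islands}, and $O=B\setminus I$ is the
\emph{ocean}.
\end{defn}

\begin{lem}\label{lem:island}
Every island $A$ satisfies $|\partial A|\leq|A|/K$ and $|A|\leq v$.
Moreover $o\in O$.
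\end{lem}

\begin{proof}
The function $F$ is additive over components, so $F(A)\geq0$ by
maximality. By \eqref{eq:K} we get
$|\partial A|\leq|A|/K\leq\frac14\psi(|A|)$. This contradicts
\eqref{eq:large} if $|A|\geq v$, and it contradicts Assumption \ref{ass}
if $o\in A$.
\end{proof}

The next lemma says that a few ocean vertices cannot link islands of
large total size.

\begin{lem}\label{lem:chain}
Let $1\leq s\leq v$, and let $X\subset B$ be a connected set that is the
union of some islands and at most $s$ ocean vertices. Then
\[|X|\leq\max\{v,\psi^{-1}(4\Delta s)\}\leq v^*/2.\]
If $o\in X$, then also $\psi(|X|)\leq2\Delta s$.
\end{lem}

\begin{proof}
Let $X'\subset X$ be a nonempty union of islands and ocean vertices with
$|X'|\leq v^*$. By Lemma \ref{lem:island} and \eqref{eq:K},
\begin{equation}\label{eq:chain}
|\partial X'|\leq\Delta s+|X'|/K\leq\Delta s+\tfrac14\psi(|X'|).
\end{equation}
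Let $t=\max\{v,\psi^{-1}(4\Delta s)\}$ and suppose that $|X|>t$. Build $X$
by adding one island or one ocean vertex at a time, keeping the set
connected. Let $X'$ be the first set in this process with $|X'|>t$. Each
step adds at most $v$ vertices, so $|X'|\leq t+v\leq v^*$. Then
\eqref{eq:large} and \eqref{eq:chain} give $\psi(|X'|)\leq4\Delta s$,
that is, $|X'|\leq t$. This is a contradiction.

For the last claim, combine \eqref{eq:chain} for $X'=X$ with Assumption
\ref{ass}.
\end{proof}

Let $E'$ be the set of edges of $G$ with no endpoint in $I$.

\begin{lem}\label{lem:expand}
If every component of $U\subset O$ has at most $v$ vertices, then
$|\partial U\cap E'|\geq|U|/K$.
\end{lem}

\begin{proof}
Both sides are additive over components, so we may assume that $U$ is
connected. By Lemma \ref{lem:chain}, the union of $U$ and the islands
adjacent to it has at most $v^*$ vertices. Hence $I\cup U$ is one of the
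sets over which $F$ was maximized, and $F(I\cup U)\leq F(I)$. Every edge
of $\partial(I\cup U)$ lies in $\partial I$ or in $\partial U\cap E'$.
Therefore
\[|U|\leq K\big(|\partial(I\cup U)|-|\partial I|\big)
\leq K|\partial U\cap E'|.\qedhere\]
\end{proof}

\section{The Walk That Jumps Over The Islands}\label{sec:trace}

Fix a number $\ell$ with
\begin{equation}\label{eq:ell}
K^2\leq\ell\leq R.
\end{equation}
We call an island \emph{deep} if it has at least $\ell$ vertices, and we
let $T$ be the union of the deep islands.

\subsection{Two Nash inequalities}

\begin{prop}\label{prop:nash}
Let $(Z,b)$ be either $(O,K^2)$ or $(B\setminus T,\ell^2)$. If $f\geq0$
vanishes outside $B$ and $\sum_{x\in Z}\mu(x)f(x)\leq1$, then
\[\|f\ind_Z\|^2\leq C\big(b+\vp(m)^2\big)\CE(f)+\frac2m
\qquad\forall m\geq1.\]
\end{prop}

\begin{proof}
Let $g=(f-1/m)_+$ and $U=\{g>0\}\cap Z$. Then $|U|\leq m$ and
$\CE(g)\leq\CE(f)$. Since $f=g+\min\{f,1/m\}$, we have
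$\|f\ind_Z\|^2\leq2\|g\ind_U\|^2+2/m$. It remains to prove that
\begin{equation}\label{eq:goal}
\sum_{x\in U}g(x)^2\leq C\big(b+\vp(m)^2\big)\CE(g).
\end{equation}

\emph{Step 1: splitting $g$.} For $s\geq0$ let $\CL_s$ be the union of the
components of $\{g>s\}$ with more than $v$ vertices, and let $\CS_s$ be the
union of the other components. Put
\[g^\CL=\int_0^\infty\ind_{\CL_s}\,ds,\qquad
g^\CS=\int_0^\infty\ind_{\CS_s}\,ds,\]
so that $g=g^\CL+g^\CS$. (In image analysis $g^\CL$ is known as an area
opening of $g$.) We record three properties.
\begin{enumerate}
\item $\CE(g^\CL)\leq\CE(g)$ and $\CE(g^\CS)\leq\CE(g)$. Indeed, let $x,y$
be neighbors with $g(x)\geq g(y)$. If $y$ lies in a component of
$\{g>s\}$, then $x$ lies in the same component. So along each edge both
summands have a gradient of the same sign as that of $g$.
\item $\{g^\CL>s\}=\CL_s$, because $\CL_s$ is decreasing and
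right-continuous in $s$.
\item Every component of the support of $g^\CS$ has at most $v$ vertices.
Indeed, two components of level sets of $g$ that intersect or are
adjacent must be nested. So the components of the support are the maximal
sets among the components of the $\CS_s$.
\end{enumerate}

\emph{Step 2: the large components.} By property (2), \eqref{eq:large} and
the subadditivity of $\psi$, Lemma \ref{lem:levels} applies to $g^\CL$.
Let $s_j$ and $g^\CL_j$ be its levels and truncations. If $2^j\leq m$ and
$i\geq j$, then $\vp(2^i)\leq\vp(m)2^{(i-j)/4}$ by \eqref{eq:quarter}.
Hence
\[2^{j/2}s_j=2^{j/2}\sum_{i\geq j}(s_i-s_{i+1})
\leq C\vp(m)\sum_{i\geq j}2^{-(i-j)/4}\CE(g_i^\CL)^{1/2}.\]
By Young's convolution inequality,
\begin{equation}\label{eq:largepart}
\sum_{x\in U}g^\CL(x)^2\leq\sum_{j:\,2^j\leq m}2^js_j^2
\leq C\vp(m)^2\CE(g).
\end{equation}

\emph{Step 3: the small components.} Write $u=g^\CS$. By property (3),
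Lemma \ref{lem:expand} applies to each of the sets $\{u^2>s\}\cap O$.
Integrating over $s$ and using the Cauchy--Schwarz inequality, we get
\[\frac1K\sum_{x\in O}u(x)^2\leq\sum_{e\in E'}|\nabla_e(u^2)|
\leq\big(2\CE(u)\big)^{1/2}\Big(2\Delta\sum_{x\in O}u(x)^2\Big)^{1/2}.\]
Thus
\begin{equation}\label{eq:smallpart}
\sum_{x\in O}u(x)^2\leq4\Delta K^2\CE(g).
\end{equation}
With \eqref{eq:largepart} this proves \eqref{eq:goal} for $Z=O$.

Now let $A$ be an island that is not deep. It has a neighbor $y_A\in O$,
since $B$ is connected and $o\in O$. Each $x\in A$ is joined to $y_A$ by a
path of at most $\ell$ edges, all of which touch $A$. Therefore
\[\sum_{x\in A}u(x)^2\leq2\ell\,u(y_A)^2
+2\ell^2\sum_{e\text{ touches }A}(\nabla_eu)^2.\]
A vertex is adjacent to at most $\Delta$ islands, and an edge touches at
most one. Summing over $A$ and using \eqref{eq:smallpart} and
\eqref{eq:ell}, we obtain
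\[\sum_{x\in B\setminus T}u(x)^2\leq C(\ell K^2+\ell^2)\CE(g)
\leq C\ell^2\CE(g).\]
This proves \eqref{eq:goal} for $Z=B\setminus T$.
\end{proof}

\subsection{Transition probabilities on the ocean}

Kill the lazy walk when it leaves $B$, and observe it only at its visits
to $O$. This gives a sub-Markov kernel $Q$ on $O$. It is reversible with
respect to $\mu$, by reversal of paths. Since $Q(x,x)\geq1/2$, its
spectrum lies in $[0,1]$. Put $q_j(x,y)=Q^j(x,y)/\mu(y)$.

Say that two ocean vertices are \emph{linked} if they are neighbors in $G$
or are adjacent to the same island. Let $\rho$ be the resulting graph
distance on $O$. Then $Q(x,y)=0$ whenever $\rho(x,y)>1$.

As in \cite{Ro10}, the walk $Q$ obeys a bound in which the lengths of the
jumps do not appear.

\begin{lem}\label{lem:ocean}
For all $x,y\in O$ and $j\geq1$,
\[\max\big\{\|q_j(x,\cdot)\|^2,\ q_{2j}(x,y)\big\}
\leq e^{-cj/K^2}+\beta(cj).\]
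\end{lem}

\begin{proof}
For $f\geq0$ on $O$, let $\tilde f\geq0$ be the extension of $f$ that is
harmonic on $I$ and vanishes outside $B$. Then $P\tilde f=Qf$ on $O$, so
\[\CE(\tilde f)=\langle f,(1-Q)f\rangle\leq\|f\|^2-\|Qf\|^2.\]
Take $f=q_i(x,\cdot)$ and apply Proposition \ref{prop:nash} to $\tilde f$
with $Z=O$. It shows that $u_i=\|q_i(x,\cdot)\|^2$ satisfies the
hypothesis of Lemma \ref{lem:iter} with $b=K^2$ and $\ep=0$. This bounds
the first quantity. The second equals
$\langle q_j(x,\cdot),q_j(y,\cdot)\rangle$.
\end{proof}

\section{The Contribution Of The Deep Islands}\label{sec:deep}

Fix $n\geq1$. Let $P_B$ be the kernel of the lazy walk killed on leaving
$B$, and define
\[h_k^B(x)=\frac{P_B^k(o,x)}{\mu(x)},\qquad
\gamma=\sum_{k=0}^{2n}h_k^B.\]
For each deep island $A$, choose an ocean neighbor $x_A$ of $A$ at which
$\gamma$ is largest. For $x\in O$ let
\[w(x)=\sum_{A\text{ deep}:\ x_A=x}|A|,\]
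and let $W$ be the operator of multiplication by $\sqrt w$. We abbreviate
$q_j=q_j(o,\cdot)$.

\begin{prop}\label{prop:master}
Under \eqref{eq:ell},
\[h_{4n}(o)\leq\beta(cn)+e^{-cn/\ell^2}+4e^{-R^2/8n}
+\frac C{n^2}\Big(\sum_{j=0}^{2n}\|Wq_j\|\Big)^2.\]
\end{prop}

\begin{proof}
If $\Pi$ has degree at most $R$, then $\Pi(P)(o,o)=\Pi(P_B)(o,o)$. Lemma
\ref{lem:carne} therefore gives
\begin{equation}\label{eq:local}
h_{4n}(o)\leq h^B_{4n}(o)+4e^{-R^2/8n}.
\end{equation}

Next we bound $\gamma$ on $T$. On $B\setminus\{o\}$ we have
$(1-P)\gamma=-h^B_{2n+1}\leq0$. So $\gamma$ is subharmonic on every island,
and it vanishes outside $B$. By the maximum principle,
$\gamma\leq\gamma(x_A)$ on each deep island $A$. The $j$-th return of the
walk to $O$ occurs at time $j$ or later, so
$\gamma\leq\sum_{j\leq2n}q_j$ on $O$. It follows that
\begin{equation}\label{eq:gammaT}
\|\gamma\ind_T\|^2\leq\Delta\|W\gamma\|^2
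\leq\Delta\Big(\sum_{j=0}^{2n}\|Wq_j\|\Big)^2.
\end{equation}

Finally, for $0\leq j\leq n$ consider the time averages
\[f_j=\frac1n\sum_{k=j}^{j+n-1}h_k^B,\qquad u_j=\|f_j\|^2.\]
They satisfy $f_j\leq\gamma/n$, $\sum_x\mu(x)f_j(x)\leq1$ and $u_0\leq1$.
Also $f_{j+1}=P_Bf_j$, and the spectrum of $P_B$ lies in $[0,1]$, so
$\CE(f_j)\leq u_j-u_{j+1}$. By Proposition \ref{prop:nash} with
$Z=B\setminus T$, the hypothesis of Lemma \ref{lem:iter} holds with
$b=\ell^2$ and $\ep=n^{-2}\|\gamma\ind_T\|^2$. Hence
\[h^B_{4n}(o)\leq\frac1{n^2}\sum_{k,l=n}^{2n-1}h^B_{k+l}(o)=u_n
\leq2\ep+e^{-cn/\ell^2}+\beta(cn).\]
Combine this with \eqref{eq:local} and \eqref{eq:gammaT}.
\end{proof}

To use the proposition we need to know that the deep islands are far from
the root and sparse.

\begin{lem}\label{lem:w}
The weight $w$ has the following properties.
\begin{enumerate}
\item $w\leq\Delta v$.
\item If $w(x)>0$, then $\rho(o,x)+1\geq\psi(\ell)/2\Delta$.
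\item If $D\geq0$ is an integer and $(v/\ell+1)(D+1)\leq R$, then
\[\sum_{y:\,\rho(x,y)\leq D}w(y)\leq v\qquad\forall x\in O.\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma \ref{lem:island}. For the other parts, note
that a $\rho$-path becomes a connected subset of $B$ once we add the
islands over which it jumps.

(2) Let $x=x_A$ and $s=\rho(o,x)+1$. If $s>v$, then
$s>\ell\geq\psi(\ell)$ and we are done. Otherwise take a shortest
$\rho$-path from $o$ to $x$, and add to it $A$ and the islands it jumps
over. The resulting set is connected, contains $o$, and has at least
$\ell$ vertices, of which $s$ are in the ocean. Lemma \ref{lem:chain}
gives $\psi(\ell)\leq2\Delta s$.

(3) Suppose that the sum exceeds $v$. Among the deep islands $A$ with
$\rho(x,x_A)\leq D$, choose a minimal family of total size greater than
$v$. It has at most $v/\ell+1$ members. Join each of the corresponding
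vertices $x_A$ to $x$ by a shortest $\rho$-path, and add the islands over
which these paths jump. Together with the chosen family, this is a
connected set with more than $v$ vertices, of which at most $R$ are in the
ocean. Since $\psi^{-1}(4\Delta R)\leq v$, this contradicts Lemma
\ref{lem:chain}.
\end{proof}

A polynomial in $Q$ of degree at most $r$ has range at most $r$ in the
distance $\rho$. So Lemma \ref{lem:carne} and Lemma \ref{lem:w}(1) give,
for $j\geq1$,
\begin{equation}\label{eq:early}
\|Wq_j\|\leq2(\Delta v)^{1/2}e^{-r^2/2j}\qquad
\text{if $w=0$ on $\{x:\rho(o,x)\leq r\}$.}
\end{equation}
In that case also $Wq_0=0$.

\section{Return Probabilities In High Dimensions}\label{sec:high}

\subsection{Dimension $d\geq4$}

We now complete the proof that $p_n(o,o)\leq Cn^{-d/2}$.

\begin{proof}[Proof of Theorem \ref{thm:power} for $d\geq4$]
Let $n$ be large and $N=\sqrt n$. Choose
\[R=\lceil N\log n\rceil,\qquad\ell=\frac N{\log n},\qquad
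D=\Big\lfloor\frac{R\ell}{4v}\Big\rfloor,\qquad
j_0=\Big\lfloor\frac{D^2}{(\log n)^2}\Big\rfloor.\]
We write $x\approx y$ if $x/y$ is bounded above and below by fixed powers
of $\log n$. From \eqref{eq:scales},
\[v\approx N^{\frac d{d-1}},\qquad K\approx N^{\frac d{(d-1)^2}},\qquad
D\approx j_0^{1/2}\approx N^{\frac{d-2}{d-1}},\qquad
\psi(\ell)\approx N^{\frac{d-1}d}.\]
For $d\geq4$ we have
\[\frac{2d}{(d-1)^2}<1,\qquad
\frac d{(d-1)^2}<\frac{d-2}{d-1}<\frac{d-1}d.\]
Thus, for large $n$, condition \eqref{eq:ell} holds, and
\[j_0\geq K^2(\log n)^2,\qquad D+1<\psi(\ell)/2\Delta,\qquad
(v/\ell+1)(D+1)\leq R.\]
By the first of these inequalities and Lemma \ref{lem:ocean},
\begin{equation}\label{eq:poly}
\max\big\{\|q_j\|^2,\ q_{2j}(x,y)\big\}\leq Cj^{-d/2}
\qquad\text{for }j_0\leq j\leq2n.
\end{equation}
By the second, $w$ vanishes within $\rho$-distance $D$ of $o$. By the
third, Lemma \ref{lem:w}(3) applies.

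We claim that, as operators on $\ell^2(O,\mu)$,
\begin{equation}\label{eq:operator}
\|WQ^{j_0}\|^2=\|WQ^{2j_0}W\|\leq Cv\,j_0^{-d/2}.
\end{equation}
Let $\Pi$ be the polynomial of Lemma \ref{lem:carne} for $k=2j_0$ and
$r=D$. Then
\[\|Q^{2j_0}-\Pi(Q)\|\leq2e^{-(\log n)^2/4}\leq j_0^{-d/2},\]
so by Lemma \ref{lem:w}(1) it is enough to bound $\|W\Pi(Q)W\|$. The
entries of $\Pi(Q)$ vanish when $\rho(x,y)>D$. By the last display and
\eqref{eq:poly}, they are at most $Cj_0^{-d/2}$ in absolute value. Hence,
for every $f$,
\begin{align*}
|\langle f,W\Pi(Q)Wf\rangle|
&\leq Cj_0^{-d/2}\sum_{\rho(x,y)\leq D}\sqrt{w(x)w(y)}\,|f(x)f(y)|\\
&\leq Cj_0^{-d/2}\sum_xf(x)^2\sum_{y:\,\rho(x,y)\leq D}w(y)
\leq Cv\,j_0^{-d/2}\|f\|^2,
\end{align*}
where the last step is Lemma \ref{lem:w}(3). This proves
\eqref{eq:operator}.

For $2j_0\leq j\leq2n$, write $q_j=Q^{j_0}q_{j-j_0}$. Then
\eqref{eq:operator} and \eqref{eq:poly} give
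\[\|Wq_j\|\leq Cv^{1/2}j_0^{-d/4}j^{-d/4}
\leq Cv^{1/2}j_0^{1-d/2}j^{-1},\]
because $d\geq4$. For $j<2j_0$, \eqref{eq:early} gives
$\|Wq_j\|\leq Cv^{1/2}e^{-(\log n)^2/4}$. Summing over $j$,
\[\frac1{n^2}\Big(\sum_{j=0}^{2n}\|Wq_j\|\Big)^2
\leq\frac{Cv\,j_0^{2-d}(\log n)^2}{n^2}
\approx N^{\frac{d-2(d-2)^2}{d-1}-4}
=N^{-d-\frac{(d-2)^2}{d-1}}.\]
For large $n$ this is at most $N^{-d}=n^{-d/2}$. Of the other terms in
Proposition \ref{prop:master}, the first is at most $Cn^{-d/2}$ and the
next two are at most $Ce^{-c(\log n)^2}$. Therefore
$h_{4n}(o)\leq Cn^{-d/2}$.
\end{proof}

\subsection{Logarithmic profiles}

Here we prove the bound $p_n(o,o)\leq Ce^{-cL(n)}$. For this only the
distance from the root to the deep islands matters.

\begin{proof}[Proof of Theorem \ref{thm:log}]
Let $n$ be large and $L=L(n)$. Choose
\[R=\lceil\sqrt{nL}\rceil,\qquad\ell=\sqrt{n/L}.\]
Then $v\leq n$ and $K\leq C(\log n)^a$, so \eqref{eq:ell} holds. The first
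three terms in Proposition \ref{prop:master} are at most $Ce^{-cL}$. By
\eqref{eq:L},
\[\psi(\ell)\geq c\,\ell(\log n)^{-a}=cL^{a+1}.\]
So by Lemma \ref{lem:w}(2), $w$ vanishes within $\rho$-distance
$cL^{a+1}$ of $o$.

If $j\leq L^{2a+1}$, then \eqref{eq:early} gives
$\|Wq_j\|\leq C\sqrt n\,e^{-cL}$. If $j>L^{2a+1}$, then $j/K^2\geq cL$ and
$\beta(cj)\leq Ce^{-cL}$, so the same bound follows from Lemma
\ref{lem:ocean} and Lemma \ref{lem:w}(1). The last term in Proposition
\ref{prop:master} is thus at most $Cne^{-cL}$. Since $L/\log n\to\infty$,
we conclude that $h_{4n}(o)\leq Ce^{-cL}$.
\end{proof}

\section{The Distance From The Root}\label{sec:diff}

We turn to Theorem \ref{thm:diff}. We use Nash's entropy method
\cite{Na58}, in the form it takes in \cite{Ba04} and
\cite[Section 6]{Ro10}. In those papers the lower bound on the entropy
comes from a bound on $\max_yp_n(o,y)$. Proposition \ref{prop:sharp} shows
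that the anchored inequality does not provide one, but the return
probability is enough.

\begin{proof}[Proof of Theorem \ref{thm:diff}]
Let $Y_t=X_{N_t}$, where $N_t$ is an independent Poisson process of rate
one, and let $f_t(x)=\BP(Y_t=x)/\mu(x)$. Define
\[M(t)=\BE|Y_t|,\qquad H(t)=-\BE\log f_t(Y_t).\]
The series defining these functions may be differentiated term by term
for $t>0$. Indeed $|Y_t|\leq N_t$, and
$|\log f_t(x)|=O((1+|x|)^2)$ locally uniformly in $t$. For $t\geq1$ we
have three inequalities:
\begin{align}
H(t)&\geq\tfrac d2\log t-C_1,\label{eq:e1}\\
H(t)&\leq d\log(1+M(t))+C,\label{eq:e2}\\
M'(t)^2&\leq H'(t).\label{eq:e3}
\end{align}

For \eqref{eq:e1}, Jensen's inequality gives
$H(t)\geq-\log\|f_t\|^2=-\log f_{2t}(o)$. Averaging Theorem
\ref{thm:power} over $N_{2t}$ gives $f_{2t}(o)\leq Ct^{-d/2}$.

For \eqref{eq:e2}, compare the law of $Y_t$ with the probability measure
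proportional to $\mu(x)e^{-|x|/(1+M(t))}$. The relative entropy is
nonnegative, and by the volume bound the normalizing constant is at most
$C(1+M(t))^d$.

For \eqref{eq:e3}, summation by parts gives
$H'=\sum_e\nabla_ef_t\,\nabla_e\log f_t$ and
$|M'|\leq\sum_e|\nabla_ef_t|$. Now use the Cauchy--Schwarz inequality, the
identity $\sum_{\{x,y\}\in E}(f_t(x)+f_t(y))=1$, and the bound
$(s-s')^2/(s+s')\leq(s-s')(\log s-\log s')$.

Let $\Theta(t)=H(t)-\frac d2\log t+C_1$, which is nonnegative by
\eqref{eq:e1}. By \eqref{eq:e3} and the concavity of the square root,
\[M'(s)\leq\Big(\frac d{2s}+\Theta'(s)\Big)^{1/2}
\leq\sqrt{\frac d{2s}}+\Theta'(s)\sqrt{\frac s{2d}}.\]
Integrating by parts over $[1,t]$ and using $\Theta\geq0$, we get the
second inequality in
\[c\,e^{\Theta(t)/d}\sqrt t\leq1+M(t)\leq C(1+\Theta(t))\sqrt t.\]
The first one is \eqref{eq:e2}. Hence $\Theta$ is bounded and
$M(t)\leq C\sqrt t$. It follows that
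$\BE|X_n|\leq M(n)+\BE|N_n-n|\leq C\sqrt n$.

For the lower bounds, the Cauchy--Schwarz inequality gives
\[\BP(|X_n|\leq r)^2\leq Cr^dp_{2n}(o,o)\qquad\forall r\geq1.\]
If $r$ is a large multiple of $\sqrt n$, the left side is at least $1/4$,
so $p_{2n}(o,o)\geq cn^{-d/2}$. If $r$ is a small multiple of $\sqrt n$,
the right side is at most $1/4$ by Theorem \ref{thm:power}, so
$\BE|X_n|\geq c\sqrt n$ for large $n$. For the remaining $n$ it suffices
that $\BP(|X_n|=n)\geq\Delta^{-n}$.
\end{proof}

\section{Examples}\label{sec:ex}

Both examples in Proposition \ref{prop:sharp} are obtained by attaching a
single long path to a well behaved graph.

\begin{lem}\label{lem:pipe}
Let $G_0$ satisfy Assumption \ref{ass} with profile $\vp$, and let
$\ell\geq2$ be an integer. Let $x\neq o$ be a vertex such that every
finite connected set containing $o$ and $x$ has at least $\psi(\ell)$
boundary edges. Form $G$ by attaching to $x$ a path $A$ of $\ell$ new
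vertices. Then $G$ satisfies Assumption \ref{ass} with profile $2\vp$, and
\[\BP(X_n\in A)\geq\frac c\ell\,e^{-Cn/\ell^2}\,\BP_{G_0}(\tau_x<n),\]
where $\tau_x$ is the hitting time of $x$.
\end{lem}

\begin{proof}
Let $S\ni o$ be finite and connected, and let $S_0=S\setminus A$. If $S$
misses $A$ there is nothing to prove. Otherwise $S_0$ is connected and
contains $x$, so
\[|\partial S|\geq\max\{\psi(|S_0|),\psi(\ell)\}\geq\tfrac12\psi(|S|).\]

The walks on $G$ and $G_0$ agree until time $\tau_x$. The next step enters
$A$ with probability at least $c$. Number the vertices of $A$ by
$1,\dots,\ell$, starting next to $x$. For the walk killed at $x$, the
function $i\mapsto\sin(\pi i/2\ell)$ is an eigenfunction with eigenvalue
$\cos(\pi/2\ell)$, and it is bounded by one. So from vertex $1$ the walk
stays in $A$ for $n$ steps with probability at least
$\sin(\pi/2\ell)\cos^n(\pi/2\ell)$.
\end{proof}

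\begin{proof}[Proof of Proposition \ref{prop:sharp}]
(1) Take $G_0=\BZ^d$, which satisfies Assumption \ref{ass} with
$\kappa=1$. Let $\ell=\lceil\sqrt n\rceil$,
$r=\lceil\ell^{1-1/d}\rceil$ and $x=re_1$. A finite connected set
containing $0$ and $x$ meets at least $r$ lines parallel to $e_2$, and
each of them contains a boundary edge. So Lemma \ref{lem:pipe} applies.
Since $r^2=o(n)$, the local central limit theorem gives
$\BP_{G_0}(\tau_x<n)\geq cr^{2-d}$. Thus some $y\in A$ satisfies
\[p_n(o,y)\geq cr^{2-d}\ell^{-2}\geq cn^{-\frac d2+\frac{d-2}{2d}}.\]

(2) Let $m(k)=\lfloor k^{1/(a+1)}\rfloor$. For $k\geq0$ let $H_k$ be an
expander with $2^{m(k)}$ vertices. That is, the degrees are uniformly
bounded, and every set $U$ of at most half of the vertices has at least
$c|U|$ boundary edges in $H_k$. Join each vertex of $H_{k+1}$ to one
parent in $H_k$, so that every vertex of $H_k$ has one or two children.
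Call the resulting graph $G_0$, and let $o$ be the only vertex of $H_0$.

Let $S$ be finite. Each level of which $S$ occupies at most half
contributes at least $c|S\cap H_k|$ edges to $\partial S$. Suppose that
$S$ occupies more than half of some level, and let $H_k$ be the last such
level. Either $|S\cap H_{k+1}|\geq|H_k|/4$, or at least $|H_k|/4$ vertices
of $S\cap H_k$ have no child in $S$. In both cases
$|\partial S|\geq c|H_k|$. Moreover
\[|H_0\cup\dots\cup H_k|\leq C(1+m(k))^a|H_k|,\qquad
m(k)\leq\log_2(2|S|).\]
So $G_0$ satisfies Assumption \ref{ass} with the logarithmic profile of
order $a$, for all large enough $\kappa$.

Let $L=L(n)$, $\ell=\lceil\sqrt{n/L}\rceil$ and $r=\lceil L^{a+1}\rceil$.
If $\kappa$ is a large enough constant, then $\psi(\ell)\leq r/2$. A finite
connected set containing $o$ and a vertex of $H_r$ meets every level $H_k$
with $r/2\leq k\leq r$. If it contains one of these levels, it has more
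than $\ell$ vertices. If not, each of them contains a boundary edge.
Either way its boundary has at least $\psi(\ell)$ edges, so Lemma
\ref{lem:pipe} applies to every $x\in H_r$.

At each step the level of the walk on $G_0$ increases with probability at
least $1/\Delta$, and it is at least as likely to increase as to decrease.
So the square of the level grows by at least $1/\Delta$ in conditional
expectation, and the mean hitting time of $H_r$ is at most
$\Delta r^2=o(n)$. Hence some $x\in H_r$ satisfies
\[\BP_{G_0}(\tau_x<n)\geq2^{-m(r)-1}\geq e^{-CL}.\]
Attach the path at this $x$. Lemma \ref{lem:pipe} gives
$\BP(X_n\in A)\geq e^{-CL}$, and by the Cauchy--Schwarz inequality
\[p_{2n}(o,o)\geq\frac{\BP(X_n\in A)^2}{2\ell}\geq e^{-CL}.\qedhere\]
\end{proof}

\section{Conjectures And Open Questions}\label{sec:open}

The change of method at $d=4$ reflects a real obstruction. Attach to the
origin of $\BZ^d$ a path of two edges, with conductances $1/n$ and $1$ in
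this order. The weighted anchored inequality of dimension $d$ holds
uniformly in $n$. Yet the walk can enter the trap at once, stay there, and
leave just in time, so $p_{2n}(o,o)\geq cn^{-2}$. This is the trapping
mechanism of \cite{BBHK08}. Thus for $d>4$ Theorem \ref{thm:power} fails
for networks with arbitrarily small conductances. Our proof uses that in
an unweighted graph a trap can hold the walk for a long time only if it is
large. It also uses the bound on the degrees, which makes it cheap to join
a set to the root.

\begin{ques}
Does Theorem \ref{thm:power} hold for $d\geq4$ on unweighted graphs of
unbounded degree, when the size of a set is measured by the sum of its
degrees?
\end{ques}

We expect the first example of Sect.~\ref{sec:ex} to be the worst one.

\begin{conj}
Under Assumption \ref{ass} with the profile of dimension $d>2$,
\[\max_yp_n(o,y)\leq Cn^{-\frac d2+\frac{d-2}{2d}}.\]
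\end{conj}

By Theorem \ref{thm:power}, the anchored and the usual inequalities give
the same bound for polynomial profiles. By Proposition \ref{prop:sharp},
they do not for logarithmic ones.

\begin{ques}
For which profiles between these two families does Assumption \ref{ass}
imply $p_n(o,o)\leq C\beta(cn)$?
\end{ques}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:iter}]
We may assume that $u_n>2\ep$. Then $u_j>2\ep$ for all $j\leq n$. Take
$m=8/u_j$ in the hypothesis. Since $\psi$ is nondecreasing, we have
$\vp(8s)\leq8\vp(s)$, and we obtain
\[\log\frac{u_j}{u_{j+1}}\geq\frac{u_j-u_{j+1}}{u_j}
\geq\frac{c}{\max\{b,\vp(1/u_j)^2\}}.\]
If the maximum equals $b$ for at least half of the indices $j<n$, then
$u_n\leq e^{-cn/2b}$. Otherwise, for at least half of the indices,
\[\Gamma(1/u_{j+1})-\Gamma(1/u_j)
\geq\vp(1/u_j)^2\log\frac{u_j}{u_{j+1}}\geq c.\]
The remaining increments are nonnegative. So $\Gamma(1/u_n)\geq cn/2$,
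that is, $u_n\leq\beta(cn/2)$.
\end{proof}

\end{document}
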